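\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,a4wide,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorems \ref{thm:layers} and \ref{thm:monoidal}}
\newtheorem*{thmB}{Theorem \ref{thm:admissible}}
\newtheorem*{thmC}{Theorem \ref{thm:KM}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathsf E}\newcommand{\F}{\mathsf F}\newcommand{\K}{\mathsf K}
\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}\newcommand{\sG}{\mathsf G}
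\newcommand{\bi}{{\boldsymbol i}}\newcommand{\bj}{{\boldsymbol j}}
\newcommand{\ot}{\circledast}\newcommand{\lay}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\wt}{wt}
\newcommand{\uHom}{\underline{\Hom}}

\title{Tensor products of 2-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a tensor product of dg-2-representations for every symmetrizable Kac--Moody algebra, over any field. It is associative and unital, it categorifies the coproduct of the quantum group, and it preserves the categorical Kac--Moody relations. The factors need not be integrable, simple or of highest weight. The construction also applies to the parabolic 2-Verma modules of Naisse and Vaz. For cyclotomic KLR algebras it returns Webster's tensor product algebras.
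\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Categorical actions of Kac--Moody algebras were introduced by Chuang--Rouquier~\cite{CR}, Khovanov--Lauda~\cite{KL} and Rouquier~\cite{R}. One motivation was the proposal of Crane and Frenkel~\cite{CF} to obtain four-dimensional invariants by lifting quantum groups one categorical level. Quantum invariants are built from tensor products of representations, so this proposal requires a tensor product of 2-representations. The difficulty is that KLR algebras do not act in general on the powers of a direct sum of functors. The coproduct $F_i\otimes K_i+1\otimes F_i$ has to be lifted to a non-split extension, on a category with new morphisms.

Many particular tensor products have been categorified. Webster~\cite{W} treated products of irreducible integrable modules in all types, and Losev--Webster~\cite{LW} characterized his categories by axioms. These constructions take a list of weights as input. Much less is known about an operation on 2-representations themselves. Rouquier has announced an $A_\infty$-construction, in which the new Chevalley functor is the cone of a map between the two old ones (see~\cite{R,Mc}). Manion and Rouquier~\cite{MR} carried it out for the positive half of $\mathfrak{gl}(1|1)$. McMillan~\cite{Mc} treated $\mathfrak{sl}_2$ when one factor categorifies the two-dimensional representation. To our knowledge, no general construction has appeared.

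Naisse and Vaz~\cite{NV} extended the theory beyond integrable modules by categorifying parabolic Verma modules. They write the commutator relation as a quasi-isomorphism
\begin{equation}\label{eq:NV}
\Cone(\F_i\E_i\to\E_i\F_i)\simeq\Cone(\mathsf Q_iK_i\to\mathsf Q_iK_i^{-1}),
\end{equation}
where $K_i$ is a grading shift and $\mathsf Q_i$ is an infinite sum of shifts of the identity. Tensor products involving Verma modules for $\mathfrak{sl}_2$ were then categorified in~\cite{LNV,DN,G}, again by algebras designed for the purpose.

In this paper, we construct the tensor product in general. There are two steps. The first uses only the functors $\F_i$. We build an operad whose objects are expressions such as $\Delta(\F_iv_1,\F_k\Delta(v_2,\F_jv_3))$, and we show that it defines a monoidal structure. It is modelled on Waldhausen's construction, as presented in~\cite{DK}. Its morphisms are defined after inverting differences of dots, an idea that Brundan, Savage and Webster~\cite{BSW} used for a localized coproduct.

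The second step starts from~\eqref{eq:NV}. We read $\mathsf Q_i$ as the polynomial ring $\Bbbk[y]$ on a dot. The term $\mathsf Q_iK_i$ then becomes a functor $\K_i$ with a $\Bbbk[y]$-action, which exists whenever the $\F_i$ act. We prove that $\K_i$ is group-like for the tensor product \emph{over $\Bbbk[y]$}, and we deduce the commutator relations from this. For cyclotomic quotients, $\K_i$ and its commutation with $\F_j$ are implicit in the work of Kang and Kashiwara~\cite{KK}. We do not construct a braiding.

\subsection*{Outline of the paper}

In Section~\ref{sec:2rep}, we fix the definitions. A dg-category with an action of the KLR category is called a $\cU$-module. It is a 2-representation if the right adjoints $\E_i$ of the $\F_i$ satisfy Rouquier's relations.

In Section~\ref{sec:trees}, we construct the operad and prove a basis theorem.

In Section~\ref{sec:tensor}, we define the $\cU$-module $\cV\ot\cW$ and a functor $\Delta:\cV\otimes\cW\to\cV\ot\cW$.

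\begin{thmA}
The functor $\Delta$ induces an isomorphism of Grothendieck groups, under which $[\F_i]$ acts as $F_i\otimes K_i+1\otimes F_i$. The product $\ot$ has natural associativity and unit equivalences, which satisfy the pentagon and triangle axioms.
\end{thmA}

In Section~\ref{sec:action}, we define $\K_i$. We call a $\cU$-module admissible if the canonical maps $\F_j\E_i\to\E_i\F_j$ for $i\ne j$, and $\F_j\K_i\to\K_i\F_j$ for all $i,j$, are invertible.

\begin{thmB}
If $\cW$ is admissible, there are natural exact triangles
\[
\Delta(v,\E_iw)\to\E_i\Delta(v,w)\to\Delta(\E_iv\otimes_{\Bbbk[y]}\K_iw),
\]
and $\K_i\Delta(v,w)\cong\Delta(\K_iv\otimes_{\Bbbk[y]}\K_iw)$. If $\cV$ is admissible too, then so is $\cV\ot\cW$.
\end{thmB}

In Section~\ref{sec:KM}, we show that 2-representations are admissible and prove the main result.

\begin{thmC}
If $\cV$ and $\cW$ are 2-representations, then so is $\cV\ot\cW$. If both are integrable, then so is $\cV\ot\cW$.
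\end{thmC}

In Section~\ref{sec:examples}, we show that parabolic 2-Verma modules are admissible, and we recover Webster's algebras. Appendix~\ref{sec:app} collects what we need about dg-categories.

\section{KLR algebras and 2-representations}\label{sec:2rep}

\subsection{KLR algebras}

Fix a field $\Bbbk$ and a symmetrizable Cartan datum, with simple roots $\{\alpha_i\}_{i\in I}$, weight lattice $Y$ and bilinear form $(-|-)$. We write $\mu\le\mu'$ if $\mu'-\mu$ is a sum of simple roots. Fix the usual homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$. Thus $Q_{ii}=0$, and for $i\neq j$ the highest term of $Q_{ij}$ in $u$ is a non-zero scalar times $u^{-\alpha_i^\vee(\alpha_j)}$.

The KLR category~\cite{KL,R} has the words $\bi=i_1\cdots i_N$ in $I$ as objects. Its morphisms are generated by dots $y_k$ and crossings $\tau_k$. Distant generators commute, dots commute, and
\begin{gather}
\tau_k^2=Q_{i_ki_{k+1}}(y_k,y_{k+1}),\qquad
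\tau_ky_k-y_{k+1}\tau_k=y_k\tau_k-\tau_ky_{k+1}=\delta_{i_k,i_{k+1}},\label{eq:KLR1}\\
\tau_k\tau_{k+1}\tau_k-\tau_{k+1}\tau_k\tau_{k+1}
=\delta_{i_k,i_{k+2}}\frac{Q_{i_ki_{k+1}}(y_k,y_{k+1})-Q_{i_ki_{k+1}}(y_{k+2},y_{k+1})}{y_k-y_{k+2}}.\label{eq:KLR2}
\end{gather}
The degrees of $y_k$ and $\tau_k$ are $(\alpha_{i_k}|\alpha_{i_k})$ and $-(\alpha_{i_k}|\alpha_{i_{k+1}})$.

For $i\ne j$, choose homogeneous polynomials with $\zeta_{ij}(u,v)\zeta_{ji}(v,u)=Q_{ij}(u,v)$, and put $\zeta_{ii}=(u-v)^{-1}$. A \emph{matching} between two words is a label-preserving bijection $g$ between their letters. Its \emph{strands} are the pairs $k\mapsto g(k)$, and its length is its number of inversions. Put
\[
\phi_g:=g\cdot\prod_{k<l,\ g(k)>g(l)}\zeta_{i_ki_l}(y_k,y_l)\ \in\ \Bbbk(y_1,\dots,y_N)\rtimes S_N .
\]
We have $\phi_g\phi_{g'}=\phi_{gg'}$ if no two strands cross twice. The polynomial representation of~\cite{KL,R} is given by $\tau_k=\phi_{s_k}+\delta_{i_k,i_{k+1}}(y_k-y_{k+1})^{-1}$, and it is faithful. Choose a reduced expression of each matching $g$. The resulting elements $\tau_g$ form a basis over the polynomials in the dots, and
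\begin{equation}\label{eq:bruhat}
\tau_g\in\phi_g+\sum_{g'<g}\phi_{g'}\,\Bbbk(y_1,\dots,y_N)
\end{equation}
for the Bruhat order. Recall that this order is generated by uncrossing two strands that cross.

\subsection{2-representations}

Our dg-categories are graded, cocomplete and compactly generated, and all tensor products are derived (see Appendix~\ref{sec:app}). Grading shifts are omitted except where they matter.

\begin{defn}
A \emph{$\cU$-module} is a dg-category $\cV=\bigoplus_{\mu\in Y}\cV_\mu$ with a homotopy coherent action of the monoidal KLR category, in which $i$ acts by functors $\F_i:\cV_\mu\to\cV_{\mu-\alpha_i}$. We require the $\F_i$, and all module functors, to preserve direct sums and compact objects.
\end{defn}

The word $\bi$ acts by $\F_\bi=\F_{i_N}\cdots\F_{i_1}$. We write $\cU$ for the derived category of the KLR category. As a module, it is free on the empty word $\emptyset$. The weight of $\emptyset$ is $0$ unless the context prescribes another one. A compact object $v'\in\cV_\mu$ gives a module functor $f_{v'}:\cU\to\cV$ with $\emptyset\mapsto v'$. We denote right adjoints by $f^R$, and we put $\uHom(v',v):=f_{v'}^Rv$. The functors $f^R_{v'}$ are jointly conservative.

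Let $\E_i$ be the right adjoint of $\F_i$, with unit $\eta$ and counit $\varepsilon$. It preserves direct sums. The crossing $\F_i\F_j\to\F_j\F_i$ has a mate $\sigma_{ij}:\F_j\E_i\to\E_i\F_j$. Write $v[y]:=v\otimes\Bbbk[y]$, and define
\[
\rho_i:\ \sB_i:=\F_i\E_i\oplus\Id[y]\longrightarrow\E_i\F_i
\]
to be $\sigma_{ii}$ on the first summand and $\E_iy^r\circ\eta$ on the summand $y^r$. For a module functor $f$ we have $f^R\E_i\cong\E_if^R$. We also have a mate $f\E_i\to\E_if$, which is compatible with $\eta$, $\varepsilon$ and the $\sigma_{ij}$.

\begin{defn}\label{def:2rep}
A $\cU$-module is a \emph{2-representation} if the $\E_i$ preserve compact objects, $\sigma_{ij}$ is invertible for $i\ne j$, and the following holds for all $i$.
\begin{itemize}
\item[$(\mathrm R_i)$] Let $\mu\in Y$ and $d=\alpha_i^\vee(\mu)$. If $d\ge0$, then on $\cV_\mu$ the restriction of $\rho_i$ to $\F_i\E_i\oplus\bigoplus_{0\le r<d}\Id y^r$ is invertible. If $d\le0$, then on $\cV_\mu$ the map $\F_i\E_i\to\E_i\F_i\oplus\Id^{\oplus -d}$ with components $\sigma_{ii}$ and $\varepsilon\circ y^r\E_i$, for $0\le r<-d$, is invertible.
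\end{itemize}
It is \emph{integrable} if each compact object is killed by a power of each $\E_i$ and each $\F_i$.
\end{defn}

These are Rouquier's relations~\cite{R}. Hence the Kac--Moody 2-category acts on the homotopy category of compact objects, in either of its two presentations~\cite{B}. Conversely, the derived category of modules over any additive 2-representation is a 2-representation in the above sense.

\begin{rem}
Formal highest weights, as in~\cite{NV}, are included by adjoining them to $Y$ and adjoining their pairings with the $\alpha_i$ to the grading group. One may also forget the grading. Neither change affects the proofs.
\end{rem}

\section{The operad of trees}\label{sec:trees}

\subsection{Trees}

\begin{defn}
An \emph{$n$-tree} consists of weights $\mu_1,\dots,\mu_n\in Y$, a word $i_1\cdots i_N$, and a non-empty interval $J_k=[a_k,b_k]\subset\{1,\dots,n\}$ for each letter, such that
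\[
k<l\quad\Longrightarrow\quad J_k\subset J_l\ \text{ or }\ b_k<a_l .
\]
Its weight is $\sum\mu_p-\sum\alpha_{i_k}$. It is a \emph{left comb} if all $a_k=1$, a \emph{right comb} if all $b_k=n$, and \emph{standard} if all $a_k=b_k$.
\end{defn}

Note that $b_1\le\dots\le b_N$. A tree encodes an expression in $n$ inputs, built from the $\F_i$ and an associative operation $\Delta$. The interval $J_k$ lists the inputs to which the $k$th letter is applied. For example, the word $ijk$ with intervals $\{1\},\{3\},[2,3]$ is $\Delta(\F_iv_1,\F_k\Delta(v_2,\F_jv_3))$. The only $0$-tree is empty.

Let $s,t$ be $n$-trees with the same $\mu_p$. A matching $s\to t$ is \emph{monotone} if each strand $[a,b]\to[a',b']$ has $a\le a'$ and $b\le b'$. A strand is \emph{bad} if $b<a'$. A monotone matching without bad strands is \emph{allowed}. Monotone matchings are closed under composition, and those with a bad strand form an ideal. Hence we obtain a category $\cG_n$ with
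\[
\cG_n(s,t):=\bigoplus_{g\text{ allowed}}\phi_g\,\Bbbk(y_1,\dots,y_N),
\]
where we compose in the skew group algebra and then discard the terms that are not allowed. We adjoin a zero object.

A \emph{cut} of a tree $t_0$ is a letter $l$, with $J_l=[a,c]$, and an integer $a\le b<c$ such that no earlier interval contains both $b$ and $b+1$. The earlier letters with interval inside $[b+1,c]$ then form a block immediately before $l$. Let $t_1$ be obtained by changing $J_l$ to $[a,b]$ and moving $l$ in front of this block. Let $t_2$ be obtained by changing $J_l$ to $[b+1,c]$. Both are trees, and we have a \emph{basic sequence}
\begin{equation}\label{eq:basic}
t_1\xrightarrow{\ \iota\ }t_0\xrightarrow{\ \pi\ }t_2,\qquad\iota:=\phi_\xi,\quad\pi:=\phi_{\mathrm{id}},
\end{equation}
where the cycle $\xi$ moves $l$ across the block. We have $\pi\iota=0$, since the strand of $l$ is bad.

\begin{defn}
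Let $\cA_n\subset\cG_n$ be the $\Bbbk$-linear subcategory generated by the dots, the crossings $\tau_k$ with $J_k=J_{k+1}$, and the maps $\iota$ and $\pi$ of all cuts.
\end{defn}

Thus $\cA_1$ is the KLR category. We grade $\cA_n$ by
\[
\deg\phi_g:=-\sum_{k<l,\ g(k)>g(l)}(\alpha_{i_k}|\alpha_{i_l})+\sum_k\ \sum_{b_k<p\le b'_{g(k)}}(\alpha_{i_k}|\mu_p),
\]
where primes refer to the target.

\subsection{Grafting}

Let $s$ be an $n$-tree and $t$ an $m$-tree whose weight is the $p$th input weight of $s$. We define $s\circ_pt$ by replacing the $p$th input of $s$ with the $m$ inputs of $t$. The word of $t$ is inserted after the letters of $s$ with $b_k<p$. If $m=0$ and some interval becomes empty, we put $s\circ_pt:=0$. Matchings $g,g'$ induce a matching $g\circ_pg'$. For rational functions $r,r'$ we put
\[
\phi_gr\circ_p\phi_{g'}r':=\phi_{g\circ_pg'}\,rr',
\]
which is read as zero if $g\circ_pg'$ is not allowed.

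\begin{prop}\label{prop:operad}
Grafting makes $(\cA_n)_{n\ge0}$ a strict non-symmetric operad of graded categories, colored by $Y$. Grafting a basic sequence with a tree, on either side, gives a basic sequence or a contractible complex.
\end{prop}

\begin{proof}
Besides the factors of $\phi_g$ and $\phi_{g'}$, the element $\phi_{g\circ_pg'}$ contains $\prod\zeta_{i_ki_l}(y_k,y_l)$. Here $l$ runs over all letters of $t$, and $k$ over the letters of $s$ with $b_k<p\le b'_{g(k)}$. This factor does not depend on the order of the letters of $t$. It is multiplicative in $g$, because a monotone strand passes $p$ at most once.

For $m\ge1$, a strand is bad after grafting if and only if it was bad before. For $m=0$, bad strands stay bad, and a composite of two allowed strands through $\{p\}$ becomes bad. Hence $\circ_p$ is a bifunctor on the $\cG_n$. It preserves degrees, and the operad axioms hold because they hold for matchings. Grafting a generator with an identity gives a generator, an identity or zero, so the $\cA_n$ form a suboperad. Finally, a cut stays a cut, unless the whole sequence vanishes or one half of $J_l$ is deleted. In the last case one end of~\eqref{eq:basic} is zero and the remaining map is an identity.
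\end{proof}

\subsection{The basis theorem}

We say that $\psi\in\cG_n(s,t)$ has \emph{leading term} $g$ if $\psi-\phi_g$ involves only matchings shorter than $g$. Leading terms multiply, provided the product is allowed and no two strands cross twice. They are also compatible with grafting for $m\geq1$, since the number of strands that pass $p$ depends only on the source and the target.

\begin{thm}\label{thm:basis}
Suppose that $s$ is a left comb or that $t$ is a right comb. Then every allowed matching $g:s\to t$ is the leading term of some $\psi_g\in\cA_n(s,t)$. Any such family is a basis of $\cA_n(s,t)$ as a right $\Bbbk[y_1,\dots,y_N]$-module.
\end{thm}

\begin{proof}
Such a family is linearly independent. If one family spans, then so does any other, by triangularity. It is therefore enough to find one that spans.

\emph{Step 1.} Let $s,t$ be both left combs or both right combs. Then all monotone matchings are allowed. They form a lower set for the Bruhat order, because the intervals increase along both words. Let $R(s,t)$ be the set of KLR morphisms that involve only these matchings. By~\eqref{eq:bruhat}, it has the basis $\{\tau_g\mid g\text{ allowed}\}$. These spaces are closed under composition.

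We claim that $R(s,t)\subset\cA_n(s,t)$. For left combs, take $b=1,\dots,n$ in turn. Use crossings to sort the letters with interval $[1,b]$ by their targets under $g$. Those whose target has a larger interval now come last, and we enlarge their intervals to $[1,b+1]$ by maps $\iota=\phi_{\mathrm{id}}$. No two strands cross twice, so the result is $\tau_g$ for some reduced expression. For right combs, sort the letters with interval $[a,n]$ for $a=1,\dots,n$, and use $\pi$. The claim follows.

\emph{Step 2.} Let $s$ be a left comb. Let $t^L$ be obtained from $t$ by changing each $[a,b]$ to $[1,b]$. The map $p_t:=\phi_{\mathrm{id}}:t^L\to t$ is a product of maps $\pi$, applied from the first letter to the last.

For each generator $\psi:t\to t'$, there is $\tilde\psi\in R(t^L,t'^L)$ with $\psi p_t=p_{t'}\tilde\psi$. This is clear for dots, crossings and $\pi$. For $\iota=\phi_\xi$ we take $\tilde\psi=\tau_\xi$. Indeed, in each lower term of $\tau_\xi$ the letter $l$ ends inside the block, so its strand is bad. Therefore
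\[
\cA_n(s,t)=p_tR(s,t^L).
\]
If $g:s\to t$ is allowed, then $p_t\tau_g$ has leading term $g$. It remains to show that $p_t\tau_g=0$ if the monotone matching $g:s\to t$ has a bad strand. By~\eqref{eq:bruhat}, it suffices to check that uncrossing leaves a bad strand.

Suppose $k<k'$ and $l'<l$, and replace $k\mapsto l$, $k'\mapsto l'$ by $k\mapsto l'$, $k'\mapsto l$. If $k'\mapsto l'$ is bad, then so is $k\mapsto l'$, as $b_k\le b_{k'}$. Suppose $k\mapsto l$ is bad. If $J'_{l'}\subset J'_l$, then $k\mapsto l'$ is bad. Otherwise $b_{k'}\le b'_{l'}<a'_l$, and $k'\mapsto l$ is bad.

\emph{Step 3.} Let $t$ be a right comb. Let $s^\sharp$ be obtained from $s$ by changing each $[a,b]$ to $[a,n]$ and sorting the letters by decreasing $a$, keeping the order in case of ties. The sorting $g_s$ inverts exactly the pairs of disjoint intervals of $s$. The map $e_s:=\phi_{g_s}:s\to s^\sharp$ is a product of maps $\iota$, applied from the last letter to the first.

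For each generator $\psi:s'\to s$, there is $\tilde\psi\in R(s'^\sharp,s^\sharp)$ with $e_s\psi=\tilde\psi e_{s'}$. For a dot or a crossing we take the corresponding dot or crossing, and for $\iota$ the identity. For $\pi$ we take the product of crossings that moves $l$ leftwards, across the earlier letters with interval inside $[a,b]$. In each lower term one of these letters ends at $l$, which gives a bad strand. Therefore
\[
\cA_n(s,t)=R(s^\sharp,t)e_s .
\]
An allowed matching $s\to t$ inverts all pairs of disjoint intervals. So $\tau_ge_s$ has leading term $gg_s$ whenever this matching is allowed.

Otherwise $\tau_ge_s=0$. To see this, uncross two strands of $g$ as in Step 2, giving the letters of $s^\sharp$ their intervals from $s$. If $k\mapsto l$ is bad, then so is $k\mapsto l'$, as $a'_l\le a'_{l'}$. Suppose $k'\mapsto l'$ is bad. If $J_k\subset J_{k'}$, then $k\mapsto l'$ is bad. Otherwise $b_{k'}<a_k\le a'_l$, and $k'\mapsto l$ is bad.
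\end{proof}

\begin{defn}
Let $\cT_n$ be the Verdier quotient of the derived category of $\cA_n$ by the localizing subcategory generated by the three-term complexes~\eqref{eq:basic}.
\end{defn}

By Proposition~\ref{prop:operad}, the $\cT_n$ form an operad of dg-categories. We have $\cT_1=\cU$, with one copy for each input weight. The module $\cT_0$ is the derived category of $\Bbbk$, placed in weight $0$.

\begin{cor}\label{cor:homs}
If $s$ is a left comb or $t$ is a right comb, then $\Hom_{\cT_n}(s,t)=\cA_n(s,t)$. Moreover, $\cT_n$ is generated by the standard trees, by the left combs, and by the right combs.
\end{cor}

\begin{proof}
Let $s$ be a left comb. A strand $[1,p]\to J$ is allowed if and only if $p\in J$. So the allowed matchings $s\to t_0$ in~\eqref{eq:basic} are the disjoint union of those to $t_1$, composed with $\xi$, and those to $t_2$. In an allowed matching $s\to t_1$, the strand ending at $l$ does not cross the strands ending in the block. Thus $\iota\psi_g$ has leading term $\xi g$. By Theorem~\ref{thm:basis}, these elements extend to a basis whose other members are sent by $\pi$ to a basis. Hence $\cA_n(s,-)$ makes~\eqref{eq:basic} short exact.

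Let $t$ be a right comb. A strand $J\to[p,n]$ is allowed if and only if $p\in J$. If $l$ ends at $[p,n]$ with $p\le b$, then its strand stays to the right of the block. The same argument shows that $\cA_n(-,t)$ makes~\eqref{eq:basic} short exact. So left combs are left orthogonal, and right combs are right orthogonal, to the subcategory we divide by. This gives the first claim.

For the second, note that any two terms of~\eqref{eq:basic} generate the third. To reach standard trees, cut the first letter whose interval is not a point, and induct on the sum of the sizes of the intervals. To reach left combs, take the last letter whose interval does not start at $1$, and view the tree as $t_2$ for a cut with $a=1$. Both $t_0$ and $t_1$ have fewer such letters. To reach right combs, take the last letter whose interval does not end at $n$, and view the tree as $t_1$ for a cut with $c=n$.
\end{proof}

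\section{The tensor product}\label{sec:tensor}

Grafting gives $\cT_n$ one left action and $n$ right actions of $\cU$, all commuting.

\begin{defn}
The \emph{tensor product} of two $\cU$-modules is the $\cU$-module
\[
\cV\ot\cW:=\cT_2\otimes_{\cU\otimes\cU}(\cV\otimes\cW).
\]
The $2$-trees without letters give a functor $\Delta:\cV\otimes\cW\to\cV\ot\cW$. For $\cV=\cU$ we write $\Delta_0w:=\Delta(\emptyset,w)$.
\end{defn}

By Corollary~\ref{cor:homs}, the objects $\Delta(v,w)$ with $v,w$ compact are compact generators. The basic sequence with one letter gives a natural exact triangle
\begin{equation}\label{eq:F}
q^{(\alpha_i|\wt w)}\Delta(\F_iv,w)\xrightarrow{\ \iota\ }\F_i\Delta(v,w)\xrightarrow{\ \pi\ }\Delta(v,\F_iw).
\end{equation}

\subsection{Base change}

The next result reduces computations in $\cV\ot\cW$ to computations with trees.

\begin{prop}\label{prop:BC}
For module functors $f:\cV'\to\cV$ and $f':\cW'\to\cW$, the canonical maps
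\begin{align}
\Delta(f^Rv,w)&\to(f\ot1)^R\Delta(v,w)&&\text{in }\cV'\ot\cW,\label{eq:BC1}\\
\F_\bi\Delta_0f'^Rw&\to(1\ot f')^R\F_\bi\Delta_0w&&\text{in }\cU\ot\cW',\label{eq:BC2}
\end{align}
are invertible.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:flat}, we may assume that $f$, or $f'$, is the functor $\cU\to\cU$ that adds a first letter $i$. Its right adjoint sends a word $\bj$ to $\bigoplus_{j_k=i}\bj^{(k)}[y]$, where $\bj^{(k)}$ is $\bj$ without its $k$th letter. The counit has components $\tau_{k-1}\cdots\tau_1y_1^r$.

For~\eqref{eq:BC2}, we must show that
\[
\bigoplus_{j_k=i}\Hom(s,\F_\bi\Delta_0\bj^{(k)})[y]\longrightarrow\Hom(s\circ_2i,\F_\bi\Delta_0\bj)
\]
is bijective for each $2$-tree $s$. The targets are right combs. The new letter has interval $\{2\}$, so an allowed matching sends it to a letter $k$ of $\bj$. The other strands form an arbitrary allowed matching. Those that end in $\bj$ start to the right of the new letter, so they meet its strand only in $\tau_{k-1}\cdots\tau_1$. Hence the map sends a basis to a basis, by Theorem~\ref{thm:basis}.

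For~\eqref{eq:BC1}, first let $\cW=\cU$, and test with a left comb $s$. Then $s\circ_1i$ is a left comb. Its new letter has interval $\{1\}$, so an allowed matching to $\Delta(\bj,\bj')$ sends it into $\bj$. The same argument applies.

Since the $\Delta(\bj,\bj')$ generate $\cT_2$, it follows that the endofunctor $(f\ot1)^R$ of $\cT_2$ commutes with the second right action. The adjunction and the isomorphism~\eqref{eq:BC1} are therefore preserved by $-\otimes_\cU\cW$, for any $\cW$.
\end{proof}

\subsection{Layers}

\begin{thm}\label{thm:layers}
The functor $\Delta$ is fully faithful on $\cV_\mu\otimes\cW$. Its image $\lay\mu$ satisfies $\Hom(\lay{\mu'},\lay\mu)=0$ unless $\mu\le\mu'$. Moreover, $\Delta$ induces an isomorphism between the Grothendieck groups of compact objects, under which $[\F_i]$ acts as $F_i\otimes K_i+1\otimes F_i$.
\end{thm}

\begin{proof}
For compact $v',w'$, applying~\eqref{eq:BC1} to $f_{v'}$ gives
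\begin{equation}\label{eq:hom}
\Hom\bigl(\Delta(v',w'),\Delta(v,w)\bigr)\cong\Hom_{\cU\ot\cW}\bigl(\Delta_0w',\Delta(\uHom(v',v),w)\bigr).
\end{equation}
The object $\uHom(v',v)$ vanishes unless $\wt v\le\wt v'$. If the weights agree, it is $\Hom(v',v)\otimes\emptyset$. Applying~\eqref{eq:BC2} to $f_{w'}$ gives $\Hom(\Delta_0w',\Delta_0w)=\Hom(w',w)$. This proves the first two claims. So the compact objects have a semiorthogonal decomposition, and the last claim follows from~\eqref{eq:F}.
\end{proof}

We call $\lay\mu$ a \emph{layer}. By~\eqref{eq:BC1} and adjunction, $(f\ot1)^R$ preserves both $\lay\mu$ and its right orthogonal. Consequently,
\begin{equation}\label{eq:test}
z\in\lay\mu\iff(f_{v'}\ot1)^Rz\in\lay\mu\ \text{ for all compact }v'.
\end{equation}

\begin{exe}
By~\eqref{eq:BC2} we have $\Hom(\Delta_0w',\F_i\Delta_0w)=0$. So if $\wt v=\wt v'-\alpha_i$, then~\eqref{eq:F} identifies~\eqref{eq:hom} with
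\[
\Hom(\F_iv',v)\otimes_{\Bbbk[y]}\Hom(w',\F_iw)[-1].
\]
For two copies of the two-dimensional representation of $\mathfrak{sl}_2$, this is $\Bbbk\oplus\Bbbk[-1]$. It agrees with the derived Hom from the simple to the projective Verma module in the principal block of category $\mathcal O$.
\end{exe}

\subsection{Associativity}

\begin{thm}\label{thm:monoidal}
There are natural equivalences of $\cU$-modules
\[
(\cV_1\ot\cV_2)\ot\cV_3\simeq\cV_1\ot(\cV_2\ot\cV_3),\qquad\cT_0\ot\cV\simeq\cV\simeq\cV\ot\cT_0,
\]
compatible with $\Delta$, $\iota$ and $\pi$. They make the homotopy category of $\cU$-modules a monoidal category.
\end{thm}

\begin{proof}
Grafting gives functors $c_{m,n}:\cT_m\ot\cT_n\to\cT_{m+n}$ that respect all actions. We show that $c_{m,1}$ and $c_{1,n}$ are equivalences. Their images contain the standard trees. So it suffices to compare morphisms from one family of compact generators to another.

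For $c_{m,1}$, take the sources $\F_\bi\Delta(s,\emptyset)$ with $s$ a left comb, and the targets $\Delta(t,\bj)$. In $\cT_2$ there are no morphisms from $\F_\bi\Delta(\emptyset,\emptyset)$ to $\Delta(\bj',\bj)$ unless $\bj'$ is empty. Hence~\eqref{eq:BC1} gives
\[
\Hom_{\cT_m\ot\cU}\bigl(\F_\bi\Delta(s,\emptyset),\Delta(t,\bj)\bigr)\cong\cA_m(s,t)\otimes\cA_1(\bi,\bj),
\]
where $\psi\otimes\psi'$ corresponds to $\Delta(\psi,\psi')\pi\cdots\pi$. In $\cT_{m+1}$ the source is a left comb. An allowed matching sends $\bi$ to $\bj$ and $s$ to $t$. So the images of the $\psi_g\otimes\psi_{g'}$ form a basis, by Theorem~\ref{thm:basis}.

For $c_{1,n}$, take the sources $\Delta(\bj,s)$, and the targets $\F_\bi\Delta_0t$ with $t$ a right comb. In the same way,~\eqref{eq:BC2} identifies the morphisms with $\cA_1(\bj,\bi)\otimes\cA_n(s,t)$, through $\iota\cdots\iota\,\Delta(\psi,\psi')$. In $\cT_{1+n}$ the target is a right comb, and we again obtain a basis.

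After tensoring with the modules, $c_{1,2}^{-1}c_{2,1}$ gives the associator, and $c_{0,1},c_{1,0}$ give the unit constraints. Each vertex of the pentagon maps to $\cT_4\otimes_{\cU^{\otimes4}}(\cV_1\otimes\dots\otimes\cV_4)$. The five edges commute with these maps, because grafting is associative. One of the maps comes from $c_{3,1}(c_{2,1}\ot1)$ and is an equivalence. Hence the pentagon commutes. The triangle axiom follows likewise by mapping to $\cT_2$.
\end{proof}

\section{Categorical action}\label{sec:action}

We now compute $\E_i$ on a tensor product. The map $\pi$ in~\eqref{eq:F} has a mate, and we name its cone:
\begin{equation}\label{eq:C}
\Delta(v,\E_iw)\xrightarrow{\ \pi^\vee\ }\E_i\Delta(v,w)\longrightarrow\sC_i(v,w).
\end{equation}
A module functor $f$ in the first variable gives natural maps $(f\ot1)\sC_i(v,w)\to\sC_i(fv,w)$. By~\eqref{eq:BC1}, they induce isomorphisms
\begin{equation}\label{eq:CBC}
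\sC_i(f^Rv,w)\cong(f\ot1)^R\sC_i(v,w).
\end{equation}

\subsection{The Cartan functors}

\begin{lem}\label{lem:free}
In $\cU\ot\cW$, we have $\sC_i(\emptyset,w)=0$, and the maps $\rho_i$ and $\sigma_{ij}$, for $i\neq j$, are invertible.
\end{lem}

\begin{proof}
The objects $\F_\bi\Delta_0w$ generate $\cU\ot\cW$. So by~\eqref{eq:BC2}, the jointly conservative functors $(1\ot f_{w'})^R$ commute with $\Delta_0$ and the $\F_j$. They also commute with the $\E_i$. Hence we may take $\cW=\cU$.

Let $t$ be a right comb with $N$ letters, and $s$ any $2$-tree. The last letter of $\F_is$ has interval $[1,2]$, so it can be matched with any letter $i$ of $t$. Theorem~\ref{thm:basis} gives $\E_it\cong\bigoplus_{i_k=i}t^{(k)}[y]$, with counit $\tau_k\cdots\tau_{N-1}y_N^r$. Taking $t=\Delta_0\bj$ proves the first claim. By~\eqref{eq:KLR1}, the map $\sigma_{ij}$ sends the summands of $\F_j\E_it$ to the corresponding summands of $\E_i\F_jt$, modulo those with $k=N+1$. The latter exist only if $i=j$, and then they are the image of $t[y]$.
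\end{proof}

The module functor $\cU\to\cT_0$ and the unit constraint give a module functor
\[
\sG:\cU\ot\cW\to\cW .
\]
It kills $\Delta(\bj,w)$ for $\bj\ne\emptyset$, and $\sG\Delta_0=\Id$. By Theorem~\ref{thm:layers} it is left adjoint to $\Delta_0$.

\begin{defn}
The \emph{Cartan functor} of $\cW$ is $\K_iw:=\sG\E_i\Delta(\F_i\emptyset,w)$. The dot on $\F_i\emptyset$ gives it an action of $\Bbbk[y]$.
\end{defn}

The dot on $\E_i$ gives a second, commuting action. In a product $\otimes_{\Bbbk[y]}$, we always use the dot on $\E_i$ for the left factor.

Lemma~\ref{lem:free} identifies $\sG\E_i\F_i\Delta_0$ with $\sB_i$, and $\sG\E_i\Delta_0\F_i$ with $\E_i\F_i$. So applying $\sG\E_i$ to~\eqref{eq:F} for $v=\emptyset$ gives an exact triangle
\begin{equation}\label{eq:K}
\K_i\longrightarrow\sB_i\xrightarrow{\ \rho_i\ }\E_i\F_i .
\end{equation}
The second map is $\rho_i$ because $\sG\pi$ is the identity and the mate $\sG\E_i\to\E_i\sG$ is compatible with $\rho_i$. In particular $\Cone(\sigma_{ii})\cong\Cone(\K_i\to\Id[y])$. At an object $w$ with $\K_iw\cong w[y]$, this is the relation~\eqref{eq:NV}, up to the normalization of $\E_i$.

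There is a morphism of basic sequences in $\cA_2$:
\begin{equation}\label{eq:ladder}
\begin{tikzcd}
\F_i\Delta(\F_jv,w)\ar[r,"\iota"]\ar[d,"\pi"]&\F_i\F_j\Delta(v,w)\ar[r,"\pi"]\ar[d,"\pi\tau"]&\F_i\Delta(v,\F_jw)\ar[d,"\tau\pi"]\\
\Delta(\F_jv,\F_iw)\ar[r,"\iota"]&\F_j\Delta(v,\F_iw)\ar[r,"\pi"]&\Delta(v,\F_j\F_iw).
\end{tikzcd}
\end{equation}
Indeed, both composites are $\phi_{s_1}$ in the left square, and $\tau_1$ in the right one. Exchange $i$ and $j$, put $v=\emptyset$, apply $\E_i$, precompose with $\sigma_{ij}$, and apply $\sG$. We obtain a morphism of triangles
\begin{equation}\label{eq:gamma}
\begin{tikzcd}
\F_j\K_i\ar[r]\ar[d,"\gamma_{ij}"]&\F_j\sB_i\ar[r]\ar[d]&\F_j\E_i\F_i\ar[d,"T"]\\
\K_i\F_j\ar[r]&\sB_i\F_j\ar[r]&\E_i\F_i\F_j,
\end{tikzcd}
\qquad T:=\E_i\tau\circ\sigma_{ij}\F_i .
\end{equation}
The middle map is the image under $\sG$ of $\E_i\F_i\pi\circ T$, where $T$ is formed in $\cU\ot\cW$. Under adjunction, $T$ sends $h:\F_iz\to\F_iw$ to $\tau\circ\F_jh\circ\tau$.

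\begin{defn}
A $\cU$-module is \emph{admissible} if $\sigma_{ij}$ is invertible for $i\neq j$, and $\gamma_{ij}$ is invertible for all $i,j$.
\end{defn}

\begin{thm}\label{thm:admissible}
If $\cW$ is admissible, there are exact triangles
\begin{equation}\label{eq:E}
\Delta(v,\E_iw)\to\E_i\Delta(v,w)\to\Delta(\E_iv\otimes_{\Bbbk[y]}\K_iw),
\end{equation}
natural in $v$, $w$ and $\cV$, and $\K_i\Delta(v,w)\cong\Delta(\K_iv\otimes_{\Bbbk[y]}\K_iw)$. If $\cV$ is admissible too, then so is $\cV\ot\cW$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:admissible}}

The mates of the vertical maps in~\eqref{eq:ladder} are $\pi^\vee$, $\sigma_{ij}\circ\F_j\pi^\vee$ and $\pi^\vee\circ\Delta(v,\sigma_{ij})$. Let $M_1$ and $M_2$ be the cones of the last two. We get exact triangles
\begin{equation}\label{eq:three}
\begin{gathered}
\sC_i(\F_jv,w)\to M_1\to M_2,\\
\F_j\sC_i(v,w)\to M_1\to\Cone(\sigma_{ij})\Delta(v,w),\\
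\Delta(v,\Cone(\sigma_{ij})w)\to M_2\to\sC_i(v,\F_jw).
\end{gathered}
\end{equation}
Let $\gamma_v:\F_j\sC_i(v,w)\to\sC_i(v,\F_jw)$ be the composite through $M_1$ and $M_2$. It is induced by $\E_i\pi\circ\sigma_{ij}$, and it is natural in $v$ and $\cV$.

Take $v=\emptyset$. By Lemma~\ref{lem:free}, both $M_1$ and $M_2$ lie in the image of $\Delta_0$. Hence
\begin{equation}\label{eq:oneletter}
\sC_i(\F_i\emptyset,w)\cong\Delta_0\K_iw,\qquad
\sC_i(\F_j\emptyset,w)\cong\Delta_0\Cone(\sigma_{ij})w[-1]\quad(j\ne i).
\end{equation}
We have $\sG\gamma_{\F_i\emptyset}=\gamma_{ij}$. By~\eqref{eq:F}, this map is invertible if and only if the cone of $\gamma_{\F_i\emptyset}$ lies in $\lay{-\alpha_j}$.

Now let $v\in\cV_\mu$, and let $f:\cU\otimes\cV_{\mu+\alpha_i}\to\cV$ be the action. Then $f^Rv=\F_i\emptyset\otimes_{\Bbbk[y]}\E_iv$. By~\eqref{eq:CBC} and~\eqref{eq:oneletter}, the counit of $f\ot1$ gives a map
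\[
\chi:\Delta(\E_iv\otimes_{\Bbbk[y]}\K_iw)=(f\ot1)\sC_i(f^Rv,w)\longrightarrow\sC_i(v,w),
\]
natural in $v$, $w$ and $\cV$. The functor $f$ is an equivalence in weight $\mu+\alpha_i$. So by~\eqref{eq:BC1}, the map $\chi$ is invertible if and only if $\sC_i(v,w)\in\lay{\mu+\alpha_i}$.

\begin{prop}\label{prop:criterion}
The following are equivalent:
\begin{enumerate}
\item $\cW$ is admissible;
\item $\sC_i(v,w)\in\lay{\wt v+\alpha_i}$ for all $i$, all $w$, and all words $v\in\cU$;
\item $\chi$ is invertible for all $i$, $w$, $\cV$ and $v$.
\end{enumerate}
\end{prop}

\begin{proof}
The equivalence of (2) and (3) follows from~\eqref{eq:test} and~\eqref{eq:CBC}. By~\eqref{eq:oneletter}, condition (2) for one-letter words says that $\sigma_{ij}$ is invertible on $\cW$ for $i\neq j$. Assume this from now on.

Let $v$ be a word of weight $\mu$. In~\eqref{eq:three}, the two terms involving $\Cone(\sigma_{ij})$ vanish if $i\ne j$. If $i=j$, they lie in $\lay\mu$, by Lemma~\ref{lem:free}. Therefore
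\begin{equation}\label{eq:step}
\sC_i(\F_jv,w)\in\lay{\mu-\alpha_j+\alpha_i}\iff\Cone(\gamma_v)\in\lay{\mu-\alpha_j+\alpha_i}.
\end{equation}
Taking $v=\F_i\emptyset$ shows that (2) implies (1).

Conversely, assume (1), and suppose by induction that (2) holds for $v$. Then $\chi$ identifies $\gamma_v$ with $(f\ot1)\gamma_{f^Rv}$. The cone of $\gamma_{f^Rv}$ is $\Cone(\gamma_{\F_i\emptyset})\otimes_{\Bbbk[y]}\E_iv$, which lies in $\lay{\mu+\alpha_i-\alpha_j}$. By~\eqref{eq:step}, condition (2) holds for $\F_jv$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:admissible}]
Proposition~\ref{prop:criterion} gives~\eqref{eq:E}. Put $\cX=\cV\ot\cW$. By Theorem~\ref{thm:monoidal}, we may identify $\cU\ot\cX$ with $(\cU\ot\cV)\ot\cW$, and the functor $\sG$ of $\cX$ with $\sG\ot1$. For $z\in\cU\ot\cV$, applying it to~\eqref{eq:E} gives
\begin{equation}\label{eq:GE}
\Delta(\sG z,\E_iw)\to\sG\E_i\Delta(z,w)\to\Delta(\sG\E_iz\otimes_{\Bbbk[y]}\K_iw).
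\end{equation}
For $z=\Delta(\F_i\emptyset,v)$ the first term vanishes, and we obtain the formula for $\K_i\Delta(v,w)$.

Suppose $\cV$ is admissible, and let $\bj$ be a word of weight $\mu$. Applying~\eqref{eq:E} twice shows that $\E_i\Delta(\bj,\Delta(v,w))$ lies in the localizing subcategory of $\cU\ot\cX$ generated by $\lay\mu$ and $\lay{\mu+\alpha_i}$. The same is then true of $\sC_i(\bj,x)$ for all $x\in\cX$. By~\eqref{eq:CBC} and Lemma~\ref{lem:free}, this object is right orthogonal to $\lay\mu$. So it lies in $\lay{\mu+\alpha_i}$, by Theorem~\ref{thm:layers}. Proposition~\ref{prop:criterion} shows that $\cX$ is admissible.
\end{proof}

\section{The Kac--Moody relations}\label{sec:KM}

We fix $i\in I$ and omit it from $\E_i,\F_i,\K_i,\sB_i$ and $\rho_i$.

\subsection{A generating series}

For $r\ge0$, let $\beta_r:\sB\to\Id$ be the projection onto the summand $y^r$. Let $\beta_{-r-1}$ be $-\varepsilon\circ y^r\E$ on $\F\E$, and zero on $\Id[y]$. Put
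\[
\beta:=\sum_{r\in\mathbb Z}\beta_ru^r .
\]
On each summand of $\sB$ this is a Laurent series in $u^{-1}$. We use the same letter for its composite with $\K\to\sB$. We call a series \emph{monic of degree $d$} if its highest term is a non-zero scalar times $u^d$.

\begin{lem}\label{lem:monic}
Let $w\in\cW_\mu$ be compact and $d=\alpha_i^\vee(\mu)$. Then $(\mathrm R_i)$ holds at $w$ if and only if there is a map $\kappa_w:w\to\K w$ that induces an isomorphism $w[y]\cong\K w$, and such that $b_w:=\beta\kappa_w$ is monic of degree $d$.
\end{lem}

\begin{proof}
For either sign of $d$, condition $(\mathrm R_i)$ says that $(\rho,\beta_{\ge d}):\sB\to\E\F\oplus\bigoplus_{r\ge d}\Id$ is invertible. By~\eqref{eq:K}, this means that
\begin{equation}\label{eq:trunc}
\beta_{\ge d}:\K\to\textstyle\bigoplus_{r\ge d}\Id
\end{equation}
is invertible. In that case, let $\kappa_w$ be the inverse restricted to the summand $r=d$. We have $\beta y=u\beta$ by Lemma~\ref{lem:slide} below. So whenever $\beta\kappa_w$ is monic of degree $d$, the composite $w[y]\to\K w\to\bigoplus_{r\geq d}w$ is triangular with invertible diagonal. Both implications follow.
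\end{proof}

If $(\mathrm R_i)$ holds everywhere, this choice of $\kappa_w$ is natural in $w$. Restoring degrees, it gives
\begin{equation}\label{eq:Kfree}
\K\cong q^{(\alpha_i|\mu)}\Id[y]\quad\text{on }\cW_\mu .
\end{equation}
The next identities are a form of the bubble slide relations of~\cite{KL,B}. They hold without any invertibility assumption.

\begin{lem}\label{lem:slide}
In any $\cU$-module $\cW$, we have $\beta y=u\beta$ on $\sB=\sG\E\F\Delta_0$, for the dot on $\F$. On $\F_j\K$ we have
\[
\beta\circ\gamma_{ij}=
\begin{cases}
Q_{ij}(u,y)\circ\F_j\beta&\text{if }j\neq i,\\
-(u-y)^{-2}\circ\F_j\beta&\text{if }j=i,
\end{cases}
\]
where now $y$ is the dot on $\F_j$.
\end{lem}

\begin{proof}
We compute in $\cU\ot\cW$ and apply $\sG$ at the end. There $\rho$ is invertible, so we can evaluate $\beta$ on morphisms $h:\F z\to\F x$. It suffices to treat two kinds of $h$. The first is a polynomial $p(y)$, with $z=x$. The second is $\hat a:=\F\varepsilon\circ\tau\circ\F a$, for $a:z\to\F\E x$. Write $D=(u-y)^{-1}$ and $D_k=(u-y_k)^{-1}$. Then
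\[
\beta(p(y))=p(u),\qquad\beta(\hat a)=-\varepsilon\circ D\circ a .
\]
By~\eqref{eq:KLR1} we have $y\hat a=\widehat{ya}-\F(\varepsilon a)$. This gives $\beta(yh)=u\beta(h)$.

Put $a':=\F\sigma_{ij}\circ\tau\circ\F_ja$. Unwinding the mates, we find
\begin{gather*}
T\hat a=\F\F_j\varepsilon\circ\tau_2\tau_1\tau_2\circ\F\F_ja,\qquad
\widehat{a'}=\F\F_j\varepsilon\circ\tau_1\tau_2\tau_1\circ\F\F_ja,\\
\beta(\widehat{a'})=-\F_j\varepsilon\circ\tau D_2\tau\circ\F_ja .
\end{gather*}

Suppose $j\ne i$. Then $T(p(y))=Q_{ij}(y_2,y_1)p(y_2)$ and $\tau D_2\tau=D_1Q_{ij}(y_1,y_2)$. By~\eqref{eq:KLR2},
\[
\beta(T\hat a)=-\F_j\varepsilon\circ\Bigl(\frac{Q_{ij}(y_1,y_2)}{u-y_1}+\frac{Q_{ij}(u,y_2)-Q_{ij}(y_1,y_2)}{u-y_1}\Bigr)\circ\F_ja .
\]
For both kinds of $h$ we get $\beta(Th)=Q_{ij}(u,y)\F_j\beta(h)$, as required.

Suppose $j=i$. We claim that
\begin{equation}\label{eq:ii}
\beta(Th)=DhD-D^2\,\F\beta(h).
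\end{equation}
For $h=\hat a$, this follows from $T\hat a=\widehat{a'}$ and the nilHecke identity
\[
-\tau D_2\tau=D_1D_2\tau=D_2\tau D_2+D_1D_2^2 .
\]
For $h=p(y)$, we have $Th=\frac{p(y_1)-p(y_2)}{y_1-y_2}\tau$. Since $\tau=\widehat{\F\eta}$, we have $\beta(\tau)=-D$. Hence $\beta(Th)=(p(y)-p(u))D^2$, which proves~\eqref{eq:ii}.

Take for $h$ the counit $\F\E\F x\to\F x$ with $x=\Delta_0w$, and apply $\sG$. The term $DhD$ then factors through $\F\rho$, so it vanishes on $\F\K$.
\end{proof}

\begin{prop}\label{prop:Radm}
If $(\mathrm R_i)$ holds, then $\gamma_{ij}$ is invertible for all $j$. In particular, every 2-representation is admissible.
\end{prop}

\begin{proof}
Let $w\in\cW_\mu$ be compact, and put $d'=\alpha_i^\vee(\mu-\alpha_j)$. By Lemma~\ref{lem:slide}, the series $\beta\circ\gamma_{ij}\circ\F_j(y^r\kappa_w)$ is monic of degree $d'+r$. Hence $\beta_{\ge d'}\circ\gamma_{ij}$ is invertible at $w$. The map~\eqref{eq:trunc} is invertible at $\F_jw$, so $\gamma_{ij}$ is invertible at $w$.
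\end{proof}

\subsection{The tensor product of 2-representations}

\begin{thm}\label{thm:KM}
If $\cV$ and $\cW$ are 2-representations, then so is $\cV\ot\cW$. If both are integrable, then so is $\cV\ot\cW$. Besides~\eqref{eq:F}, there are natural exact triangles
\begin{equation}\label{eq:E2}
\Delta(v,\E_iw)\to\E_i\Delta(v,w)\to q^{(\alpha_i|\wt w)}\Delta(\E_iv,w).
\end{equation}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:Radm} and Theorem~\ref{thm:admissible}, the product is admissible. So $\sigma_{ij}$ is invertible for $i\ne j$. The triangle~\eqref{eq:E2} follows from~\eqref{eq:E} and~\eqref{eq:Kfree}. It shows that $\E$ preserves compact objects. Together with~\eqref{eq:F}, it gives the claim on integrability. It remains to check $(\mathrm R_i)$ on the generators $x=\Delta(v,w)$, with $v,w$ compact.

Using $\kappa_w$, we write the second map of~\eqref{eq:GE} as
\[
\mathrm{pr}:\sG\E\Delta(z,w)\to\Delta(\sG\E z,w).
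\]
Apply this to $\iota:\Delta(\F\emptyset,v)\to\F\Delta_0v$, and put $P:=\sG\E\Delta(\F\Delta_0v,w)$. We get a commutative diagram
\[
\begin{tikzcd}
\K x\ar[r]\ar[d,"\cong"]&P\ar[r,"e"]\ar[d,"\mathrm{pr}"]&\sB x\\
\Delta(\K v,w)\ar[r]&\Delta(\sB v,w),
\end{tikzcd}
\]
where $e=\sG\E\iota$ moves $\F$ past $w$. The top row is the first map of~\eqref{eq:K}, since in $\cA_3$ the two maps $\iota$ compose to $\iota$. We claim that
\[
\delta=\sum_r\delta_ru^r:=\beta\circ e-\Delta(\beta,b_w)\circ\mathrm{pr}
\]
vanishes. Granting this, $\Delta(\kappa_v,w)$ freely generates $\K x$ over $\Bbbk[y]$, and its image under $\beta$ is $\Delta(b_v,b_w)$. This series is monic of degree $\alpha_i^\vee(\wt x)$, so Lemma~\ref{lem:monic} finishes the proof.

The maps $e$ and $\mathrm{pr}$ commute with the dot on $\F\Delta_0v$. By Lemma~\ref{lem:slide}, we get $\delta_{r-1}=\delta_r\circ y$. So it is enough to show that $\delta_r=0$ for large $r$.

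Let $f:\cU\to\cU\ot\cV$ send $\emptyset$ to $\Delta_0v$, and consider the natural map
\[
P':=\sG(f\ot1)\E\Delta(\F\emptyset,w)\longrightarrow P .
\]
By naturality of~\eqref{eq:E}, it is the middle of a morphism of triangles. The first map is the identity of $\Delta(\F v,\E w)$. The third is the inclusion of $\Delta(v,\K w)\cong\Delta(v[y],w)$ as a summand of $\Delta(\sB v,w)$. Thus the cone of $P'\to P$ is the compact object $\Delta(\F\E v,w)$.

Since $\beta$ is compatible with module functors, the restriction of $\beta\circ e$ to $P'$ is $\sG(f\ot1)(\beta\circ\E\iota)$. Here $\beta\circ\E\iota$ takes values in the image of $\Delta_0$. As $\sG$ is left adjoint to $\Delta_0$, it equals the composite of $\E\Delta(\F\emptyset,w)\to\Delta_0\K w$ with $\Delta_0\beta$. So on $P'$, the map $\beta\circ e$ factors through $\Delta(v[y],w)$, and on the summand $y^r$ it is $u^r\Delta(v,b_w)$. The same is true of $\Delta(\beta,b_w)\circ\mathrm{pr}$.

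This comparison applies to the non-negative parts, viewed as single maps to $\bigoplus_{r\ge0}x$. Therefore $\delta_{\ge0}:P\to\bigoplus_{r\ge0}x$ vanishes on $P'$. It then factors through a compact object, and so has only finitely many non-zero components.
\end{proof}

In the conventions of~\cite{NV}, the right adjoint of $\F_i$ categorifies $q_i^{-1}K_iE_i$, where $q_i=q^{(\alpha_i|\alpha_i)/2}$. So~\eqref{eq:F} and~\eqref{eq:E2} lift the coproduct
\[
F_i\mapsto F_i\otimes K_i+1\otimes F_i,\qquad E_i\mapsto E_i\otimes1+K_i^{-1}\otimes E_i .
\]
The unit $\cT_0$ is an integrable 2-representation. Hence the 2-representations, and the integrable ones, form monoidal subcategories of the homotopy category of $\cU$-modules.

\section{2-Verma modules and tensor product algebras}\label{sec:examples}

\subsection{Parabolic 2-Verma modules}

Fix $I_f\subset I$ and weights $N=\{n_i\in\mathbb N\}_{i\in I_f}$. Let $(R_{\mathfrak b}(m),d_N)$ be the dg-enhanced KLR algebras of~\cite{NV}, with all scalars $r_i=1$. They are obtained from the KLR algebras by adjoining an odd element $\omega$ next to the first strand. If that strand has label $i$, then $d_N\omega=\pm y_1^{n_i}$ for $i\in I_f$, and $d_N\omega=0$ otherwise. The sum $\cM$ of their derived categories is a $\cU$-module, with $\F_i$ adding a strand on the right. It is the cocomplete form of the parabolic 2-Verma module. The idempotents $1_\bj$ give compact generators $P_\bj$.

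We use the following results from~\cite[\S4.1 and \S5]{NV}. The bimodules that define the $\E_i$ and $\F_i$ are cofibrant on each side. The maps $\sigma_{ij}$ are invertible for $i\ne j$, and $(\mathrm R_i)$ holds for $i\in I_f$. For every $i$, the map $\rho_i$ is injective on bimodules, and its cokernel is free over $R_{\mathfrak b}(m)$ on the elements
\[
\theta^r_{m+1}=\tau_m\cdots\tau_1\,\omega y_1^r\,\tau_1\cdots\tau_m,\qquad r\ge0 .
\]

\begin{prop}\label{prop:verma}
The $\cU$-module $\cM$ is admissible, and $\K_iP_\bj\cong P_\bj[y]$ over $\Bbbk[y]$.
\end{prop}

\begin{proof}
For $i\in I_f$, use Lemma~\ref{lem:monic} and Proposition~\ref{prop:Radm}. For $i\notin I_f$, the $\theta^r_{m+1}$ are cycles of homological degree $1$. By~\eqref{eq:K}, they identify $\K_iP_\bj$ with $\bigoplus_{r\ge0}P_\bj$. We have
\[
T(\theta^r_{m+1})=\tau_{m+1}\theta^r_{m+1}\tau_{m+1}=\theta^r_{m+2},
\]
so $\gamma_{ij}$ is invertible by~\eqref{eq:gamma}. Finally, by~\eqref{eq:KLR1}, the difference $y_{m+1}\theta^r_{m+1}-\theta^{r+1}_{m+1}$ is a sum of products of an element of $R_{\mathfrak b}(m)$ with a KLR diagram. It therefore lies in the image of $\rho_i$.
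\end{proof}

By Theorem~\ref{thm:admissible}, any tensor product of 2-representations and parabolic 2-Verma modules, in any order, is admissible. The relation~\eqref{eq:NV} holds at the generators $\Delta(v_1,\dots,v_n)$, where each $v_p$ is a compact object of a 2-representation or one of the $P_\bj$.

\subsection{Webster's algebras}

We now assume that $\Bbbk$ is algebraically closed, and we forget the grading. For a dominant weight $\lambda$, let $\cL(\lambda)$ be the derived category of the cyclotomic KLR algebras $R^\lambda$. By~\cite{KK,W}, it is an integrable 2-representation, and $\E_i,\F_i$ are exact on modules and preserve finite-dimensional ones.

For $n$-tuples of weights with the same sum, write $\underline\mu\preceq\underline\mu'$ if $\mu'_1+\dots+\mu'_p\le\mu_1+\dots+\mu_p$ for all $p$. We use the uniqueness theorem of Losev and Webster~\cite[Theorem 6.1]{LW}. Let $\mathcal C$ be an abelian integrable 2-representation whose weight categories are module categories of finite-dimensional algebras. Suppose that:
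\begin{itemize}
\item $\mathcal C$ is standardly stratified for $\preceq$, with exact standardization functor $\Delta$;
\item the sum of its strata is the category of modules over $R^{\lambda_1}\otimes\dots\otimes R^{\lambda_n}$;
\item $\F_i\Delta(M)$ and $\E_i\Delta(M)$ are filtered by the images under $\Delta$ of the $n$ corresponding functors applied to $M$.
\end{itemize}
Then $\mathcal C$ is equivalent, as a 2-representation, to the category of modules over Webster's algebra $T^{\underline\lambda}$.

\begin{thm}\label{thm:webster}
The 2-representation $\cL(\lambda_1)\ot\cdots\ot\cL(\lambda_n)$ is equivalent to the derived category of $T^{\underline\lambda}$.
\end{thm}

\begin{proof}
By Theorems~\ref{thm:layers} and~\ref{thm:monoidal}, the $n$-fold functor $\Delta$ is fully faithful on each tuple of weights. There are no morphisms from the image of $\underline\mu$ to that of $\underline\mu'$ unless $\underline\mu\preceq\underline\mu'$.

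For a left comb $s$, let $X_s$ be its value on the highest weight objects. These are compact generators. Replacing each interval of $s$ by its right endpoint gives a standard tree. Its value is $\Delta(P_s)$, for a projective module $P_s$ over $\bigotimes R^{\lambda_p}$ with weights $\underline\mu(s)$. Cutting repeatedly gives a finite filtration of $X_s$. Its top is $\Delta(P_s)$, and its other factors are objects $\Delta(P_{s'})$ with $\underline\mu(s')\succ\underline\mu(s)$.

Let $M$ be a finite-dimensional module over $\bigotimes R^{\lambda_p}$. We claim that $\Hom(X_s,\Delta(M))$ is finite-dimensional and concentrated in degree zero. If $s=\F_is'$, use adjunction,~\eqref{eq:E2} and induction on the number of letters. Otherwise $X_s=\Delta(X_{s'},v)$, with $v$ the highest weight object of $\cL(\lambda_n)$. Then, by Theorem~\ref{thm:layers}, only the part of $M$ with last weight $\lambda_n$ contributes, and we use induction on $n$.

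It follows that in each weight $A=\End(\bigoplus X_s)$ is an ordinary finite-dimensional algebra. The tensor product is the derived category of these algebras, and $\Delta$ is exact on modules. The functors $\F_i$ preserve the summands of sums of the $X_s$. So do the $\E_i$, by the same induction, using Theorem~\ref{thm:KM} and $\E_i\Delta(X_{s'},v)\cong\Delta(\E_iX_{s'},v)$. Hence the action comes from an additive 2-representation on projective $A$-modules. Its functors are biadjoint~\cite{B}, so they are exact on modules.

Let $\mathcal C_{\preceq\underline\mu}$ consist of the $A$-modules that receive no maps from the $X_s$ with $\underline\mu(s)\not\preceq\underline\mu$. The filtration of $X_s$ shows that $\Delta(P_s)$ is its largest quotient in $\mathcal C_{\preceq\underline\mu(s)}$. It also shows that every simple module is a quotient of some $\Delta(P_s)$. So the stratum $\underline\mu$ is the category of modules over $\End(\bigoplus_{\underline\mu(s)=\underline\mu}P_s)$, which is the corresponding weight component of $\bigotimes R^{\lambda_p}$. Its standardization functor is $\Delta$. This gives the first two conditions of the uniqueness theorem. The third is given by~\eqref{eq:F} and~\eqref{eq:E2}.
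\end{proof}

\appendix

\section{Summary on tensor products of dg-categories}\label{sec:app}

By a dg-category we mean the enhanced derived category $D(\cA)$ of a small graded dg-category $\cA$. Functors preserve direct sums, and diagrams commute up to coherent homotopy. We use the following standard facts, for which see~\cite[Chapter 1]{GR} and~\cite[\S\S4.4, 4.7.4, 4.8]{L}.

\begin{enumerate}
\item Dg-categories form a symmetric monoidal $\infty$-category, with $D(\cA)\otimes D(\cA')=D(\cA\otimes\cA')$. The tensor product commutes with colimits, and in particular with Verdier quotients. So the quotient of an operad by an ideal generated by compact objects is an operad.
\item For a right module $\cM$ and a left module $\cV$, the product $\cM\otimes_\cU\cV$ is the colimit of the semisimplicial bar construction. It is compactly generated by the objects $z\otimes v$ with $z,v$ compact.
\item A colimit of dg-categories is the limit of the diagram of right adjoints. Suppose that a morphism of two diagrams commutes with these right adjoints, through the canonical mates. Then the induced functor between the colimits is computed termwise on the limits~\cite[Corollary 4.7.4.18]{L}.
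\item The right adjoint of a module functor is a lax module functor. If it preserves direct sums and its lax structure is invertible, then the adjunction is preserved by $-\otimes_\cU\cW$.
\end{enumerate}

\begin{lem}\label{lem:flat}
Let $\cM$ be a right $\cU$-module and $z\in\cM$. For a module functor $f:\cV'\to\cV$, consider the canonical map
\[
z\otimes f^Rv\longrightarrow(1\otimes f)^R(z\otimes v).
\]
If it is invertible for the functors $f_{\F_i\emptyset}:\cU\to\cU$, for all $i$ and all weights of $\emptyset$, then it is invertible for every $f$.
\end{lem}

\begin{proof}
Call $f$ good if the map is invertible for all $v$. Composites of good functors are good. So are the functors $1\otimes h$ between free modules, and the tensor product of a good functor with the identity of a dg-category. Moreover, if $f_{v'}$ and $ff_{v'}$ are good for a set of compact module generators $v'$ of $\cV'$, then $f$ is good. This is because the functors $(1\otimes f_{v'})^R$ are jointly conservative.

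By hypothesis, $f_\bj$ is good for every word $\bj$. Hence the multiplication $\cU\otimes\cU\to\cU$ is good, and so are all face maps of the bar resolution $\cU^{\otimes(\bullet+1)}\otimes\cV$. By (3), the action $\cU\otimes\cV\to\cV$ is good. Therefore $f_{v'}$ is good for every compact object $v'$ of every module. Since $ff_{v'}=f_{fv'}$, every $f$ is good.
\end{proof}

\end{document}
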